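\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{geometry}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KR}{K_{\mathbb{R}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}[1]{\langle #1\rangle}

\subjclass[2020]{Primary: 37E05; Secondary: 37A25, 11J70, 11R06}
\keywords{Interval exchanges, unique ergodicity, number fields,
first return maps}

\begin{document}

\title[Interval exchanges over number fields]{Minimal non-ergodic interval
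exchanges over every real number field of degree at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine the real number fields over which every minimal
interval exchange transformation is uniquely ergodic: they are the fields of
degree at most two. Over every other real number field, in particular over
every real cubic field, we construct minimal interval exchanges with
arbitrarily many ergodic measures. Their lengths are exact solutions of a
subtractive continued fraction expansion with blocks of growing length.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The systematic study of interval exchange transformations goes back to the 1975
paper of Keane \cite{K1}, who found a criterion for minimality and conjectured
that minimality implies unique ergodicity. Counterexamples were given by Keynes
and Newton \cite{KN} and by Keane \cite{K2}, and related examples are due to
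Veech \cite{V1} and Sataev \cite{Sat}. Masur \cite{M1} and Veech \cite{V2} then
proved that almost every irreducible interval exchange is uniquely ergodic.

Such a theorem says nothing about the countable set of exchanges with algebraic
lengths. Here the basic result is due to Boshernitzan \cite{Bos}: a minimal
interval exchange whose lengths span a two-dimensional vector space over $\Q$
is uniquely ergodic. This covers the quadratic fields, for which Boshernitzan
and Carroll \cite{BC} also proved an analogue of Lagrange's theorem on periodic
continued fractions. In higher degree much of the work concerns self-similar
maps, see e.g.\ Arnoux and Yoccoz \cite{AY} and Poggiaspalla, Lowenstein and
Vivaldi \cite{PLV}.

Later constructions of minimal foliations with several ergodic measures use
infinite products of Dehn twists, see e.g.\ Gabai \cite{Gab}, Leininger, Lenzhen
and Rafi \cite{LLR} and Bestvina, Chaika and Hensel \cite{BCH}. As in
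\cite{K2}, one first chooses a rapidly growing sequence of integers and then
obtains the lengths as a limit. This does not place them in any given field.

In the present paper we answer the question to which number fields
Boshernitzan's theorem extends. It fails for every field that it does not
already cover, with no condition on subfields, signature or Galois group. It
fails for instance for $\Q(\sqrt[3]{2})$ and for $\Q(\cos\frac{2\pi}{7})$.

\begin{thm}\label{thm:main}
Let $K\subset\R$ be a number field of degree at least three and let $m\ge2$.
There is a minimal interval exchange transformation, with lengths in the ring
of integers of $K$, which has $m$ pairwise disjoint invariant Borel sets of
positive Lebesgue measure. In particular it has at least $m$ ergodic invariant
probability measures.
\end{thm}

Since an exchange with commensurable lengths is periodic, Theorem
\ref{thm:main} and Boshernitzan's theorem give the following classification.

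\begin{cor}
Let $K\subset\R$ be a number field. Every minimal interval exchange with
lengths in $K$ is uniquely ergodic if and only if $[K:\Q]\le2$.
\end{cor}

The number of intervals in our examples depends on $K$ and $m$, and we do not
estimate it. The lengths of the successive first return maps are fixed linear
combinations of consecutive terms of a sequence
$\varepsilon_k=\zeta^{-k}q^{k(k-1)/2}$, where $\zeta$ and $q$ are units of $K$.
Multiplication by $q^k$ acts on such combinations like a shift of the index. A
self-similar part of the system can therefore be run for $k$ periods at the
$k$-th step, and the whole infinite expansion reduces to finitely many
polynomial identities. The main work is to satisfy these identities with
non-negative integer coefficients.

The paper is organized as follows. In Section \ref{sec:graph} we attach
interval exchanges to weighted graphs and compute their first return maps. In
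Section \ref{sec:self} we construct a self-similar expansion over $K$, and in
Section \ref{sec:exp} we couple many copies of it to obtain the non-periodic
expansion. The invariant measures are constructed in Section \ref{sec:meas}.
Three lemmas of a technical nature are postponed to Section \ref{sec:lemmas}.

\subsection{Interval exchanges and number fields}\label{sub:notation}

An \emph{interval exchange transformation} is a bijection of a half-open
interval which is a translation on each piece of a finite partition into
half-open intervals. Its \emph{lengths} are the lengths of the pieces. It is
\emph{minimal} if every orbit is dense.

Throughout, $K\subset\R$ is a number field of degree at least three, $\OO$ is
its ring of integers and $\mathcal{B}$ is a $\Z$-basis of $\OO$ consisting of
positive numbers. The inclusion $K\subset\R$ splits the real algebra
$\KR=K\otimes_\Q\R$ into two ideals,
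\[
\KR=\R\iota\oplus K^\perp,\qquad \xi=\xi^+\iota+\xi^\perp .
\]
Here $\iota$ is an idempotent, and $K^\perp$ corresponds to the embeddings
$\sigma\ne\id$ of $K$ into $\mathbb{C}$. For $\xi\in K$ the scalar $\xi^+$ is
just $\xi$ viewed as a real number. In formulas in $\KR$, elements of $K$ always
act by multiplication in the algebra.

In the algebra $\KR\otimes_\R\KR$ we write $\xi_{(1)}=\xi\otimes1$ and
$\xi_{(2)}=1\otimes\xi$. The exchange of the two factors is denoted by
$\Psi\mapsto\Psi^T$. A symmetric tensor is called positive definite if its
matrix in a basis is.

By Dirichlet's unit theorem there is a unit $\theta>1$ with $|\sigma\theta|<1$
for all $\sigma\ne\id$. For a large integer $N$ we put
\[
\rho=\theta^N,\qquad \zeta=\rho^2,\qquad z=\zeta^+,\qquad
Z=\max_{\sigma\ne\id}|\sigma\zeta|^{-1}.
\]
Then $\rho^\perp\to0$ and $\zeta^\perp\to0$ as $N\to\infty$. The product
$z=\prod_{\sigma\ne\id}|\sigma\zeta|^{-1}$ has at least two factors and each of
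them tends to infinity. Hence
\begin{equation}\label{eq:gap}
Z=o(z).
\end{equation}

\begin{rem}
For a quadratic field one has $Z=z$. The estimate (\ref{eq:gap}) is the only
property of $K$ used below that quadratic fields do not share.
\end{rem}

\section{The Interval Exchange of a Graph}\label{sec:graph}

Our graphs are finite and may have multiple edges, but they have no loops and
no isolated vertices.

\begin{defn}
Let $\G$ be a graph with vertex set $V$ and adjacency matrix $\Omega$. The
\emph{move} at $a\in V$ is the linear map $M_a$ of $\R^V$ which replaces $x_a$
by $x_a-(\Omega x)_a$ and fixes the other coordinates. A \emph{schedule} is a
sequence $a_1,a_2,\ldots$ in which every vertex occurs infinitely often. A
vector $x$ is a \emph{solution} of the schedule if all the vectors
$x^{(n)}=M_{a_n}\cdots M_{a_1}x$, $n\ge0$, are non-negative. It is a
\emph{positive solution} if all their entries are positive.
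\end{defn}

Note that $M_a^{-1}$ adds $(\Omega x)_a$ to $x_a$, so it preserves positivity.
The matrices $M_a^{-1}$ describe the action of Dehn twists on the train track
in Penner's construction \cite{Pen}. The present section is a version of this
construction and of Rauzy induction \cite{Rau} in the form that we need.

Suppose that $\G$ is bipartite, $V=V_+\sqcup V_-$, and denote the ends of an
edge $e$ by $e_\pm\in V_\pm$. Choose permutations $\pi_\pm$ of the edges whose
cycles are the sets of edges at the vertices of $V_\pm$. For a positive vector
$x$ let $J(x)$ be the disjoint union of the intervals
\[
I_e^+(x)=[0,x_{e_+})\times\{e\},\qquad I_e^-(x)=[-x_{e_-},0)\times\{e\},
\]
and define
\[
T_x(\xi,e)=\begin{cases}
(\xi-x_{(\pi_+e)_-},\,\pi_+e), & \xi\ge0,\\
(\xi+x_{(\pi_-e)_+},\,\pi_-e), & \xi<0.
\end{cases}
\]
The two images with second coordinate $e$ are $[-x_{e_-},x_{e_+}-x_{e_-})$ and
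$[x_{e_+}-x_{e_-},x_{e_+})$, so $T_x$ is a bijection of $J(x)$. Placing the
intervals side by side we get an interval exchange whose lengths are entries
of $x$.

\begin{lem}\label{lem:return}
Let $a\in V_\pm$ and suppose that $x'=M_ax$ is positive. Then $T_{x'}$ is the
first return map of $T_x$ to $J(x')$. If $\pi_\mp e$ is an edge at $a$, then
before returning $I_e^\mp(x')$ passes once through each $I_{e'}^\pm(x)$ with
$e'$ an edge at $a$. All other intervals of $J(x')$ return in one step. The
iterates of the intervals before their return form a partition of $J(x)$.
\end{lem}

\begin{proof}
Let $a\in V_+$ have degree $d$, the other case being symmetric. Suppose that
$e^0=\pi_-e$ is an edge at $a$ and put $e^j=\pi_+^je^0$, so that $e^d=e^0$ and
$e^d_-=e_-$. For $-x_{e_-}\le\xi<0$ we get by induction
\[
T_x^{j+1}(\xi,e)=\Big(\xi+x_a-\sum_{i=1}^jx_{e^i_-},\,e^j\Big),
\qquad 0\le j\le d.
\]
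Indeed, for $j<d$ the first coordinate is at least $x'_a$, so the point lies in
$I^+_{e^j}(x)\setminus J(x')$. For $j=d$ it is $T_{x'}(\xi,e)$. On the other
intervals of $J(x')$ the maps $T_x$ and $T_{x'}$ agree. The iterates before the
return are disjoint half-open intervals of total length
$|J(x')|+d\,(\Omega x)_a=|J(x)|$, so they cover $J(x)$.
\end{proof}

\begin{prop}\label{prop:iet}
Let $x$ be a positive solution of a schedule on a connected graph, and suppose
that $x$ is a sum of $m$ linearly independent solutions. Then there is a
minimal interval exchange whose lengths are entries of $x$ and which has $m$
pairwise disjoint invariant Borel sets of positive Lebesgue measure.
\end{prop}

\begin{proof}
If the graph is not bipartite, pass to its bipartite double cover, which is
connected, and replace each move by the moves at the two lifts of its vertex.
These lifts are not adjacent, so solutions lift to solutions. We may therefore
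assume that the graph is bipartite, and we consider $T=T_x$.

By Lemma \ref{lem:return}, for each $n$ the set $J(x)$ is partitioned into
towers over the intervals $I_e^\pm(x^{(n)})$, whose floors are translates of the
base. We call these the towers of stage $n$. The vectors $x^{(n)}$ decrease to
a limit $x^{(\infty)}\ge0$. Every vertex is moved infinitely often, so
$\Omega x^{(\infty)}=0$ and hence $x^{(\infty)}=0$.

Draw an arrow with label $a\in V_\pm$ from the symbol $I_e^\mp$ to the symbol
$I_{e'}^\pm$ whenever $\pi_\mp e$ and $e'$ are edges at $a$. Since the graph is
connected, any symbol can be joined to any other by a directed path. Fix $n$.
If $n'$ is large, the sequence $a_{n'},a_{n'-1},\ldots,a_{n+1}$ contains the
labels of such a path as a subsequence, for each pair of symbols. By Lemma
\ref{lem:return} every tower of stage $n'$ then passes through the base of
every tower of stage $n$. Each forward orbit runs through a full tower of stage
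$n'$, so it visits all floors of stage $n$. Their lengths tend to zero as
$n\to\infty$, and therefore $T$ is minimal.

Let $y$ be one of the $m$ summands, so that $0\le y^{(n)}\le x^{(n)}$. Let
$\psi_n$ be the function equal to $y^{(n)}_{e_\pm}/x^{(n)}_{e_\pm}$ on the tower
over $I_e^\pm(x^{(n)})$. In passing to stage $n$, a floor belonging to the
vertex $a=a_n$ is cut into one floor belonging to $a$ and, for each edge $ab$,
one floor belonging to $b$. The other floors are unchanged. Since
$y_a^{(n-1)}=y_a^{(n)}+(\Omega y^{(n)})_a$, the sequence $\psi_n$ is a bounded
martingale for Lebesgue measure. Let $\psi$ be its limit in $L^1$. We have
$\psi_n\circ T=\psi_n$ outside the top floors, whose total length tends to
zero, so $\psi$ is invariant. Moreover the integral of $\psi$ over $I_e^\pm(x)$
is $y_{e_\pm}$. The $m$ summands thus give $m$ linearly independent invariant
functions in $L^\infty$, and the statement follows.
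\end{proof}

\section{Self-Similar Expansions}\label{sec:self}

\subsection{Kernels and realizations}

We will prescribe the lengths first and look for the graph afterwards. The next
lemma reduces this to a problem about real matrices.

\begin{defn}\label{def:kernel}
Let $\MM$ be a $\Q$-vector space with an endomorphism $s$. Let $\Theta$ be a
finite set of \emph{types}, with elements $f_\alpha,g_\alpha\in\MM$ and real
\emph{weights} $\mu_\alpha>0$ for $\alpha\in\Theta$. A \emph{kernel} for $(f,g)$
is a real matrix $\Phi$ such that
\[
\sum_{\beta\in\Theta}\mu_\beta
(\Phi_{\alpha\beta}\,s+\Phi_{\beta\alpha}\,s^2)f_\beta=g_\alpha
\quad\text{in }\MM\otimes\R,\qquad\alpha\in\Theta.
\]
A \emph{realization} of $(f,g)$ is a finite set $V$, with a surjective type map
$V\to\Theta$, and a matrix $Q$ of non-negative integers such that
\begin{equation}\label{eq:real}
\sum_{b\in V}(Q_{ab}\,s+Q_{ba}\,s^2)f_b=g_a,\qquad a\in V.
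\end{equation}
Here $f_a$ and $g_a$ depend only on the type of $a$. The graph $\G(Q)$ has
vertex set $V\times\Z/3\Z$ and $Q_{ab}$ edges between $(a,j)$ and $(b,j+1)$. We
call $j$ the \emph{phase} of $(a,j)$. Finally we define
\[
A:\Z^\Theta\times\Z^\Theta\to\MM,\qquad
A(n,n')=\sum_\beta(n_\beta\,s+n'_\beta\,s^2)f_\beta.
\]
\end{defn}

\begin{lem}\label{lem:real}
Suppose that every $g_\alpha$ lies in the image of $A$, that $\ker A$ is
generated by vectors with entries of absolute value at most $B$, and that there
is a kernel with
\[
\min_\alpha\mu_\alpha\cdot\min_{\alpha,\beta}\Phi_{\alpha\beta}>2|\Theta|B.
\]
Then $(f,g)$ has a realization in which types of equal weight occur equally
often, and in which for each $a\in V$ and each type $\beta$ there is an element
$b$ of type $\beta$ with $Q_{ab}>0$.
\end{lem}

\begin{proof}
Put $t_{\alpha\beta}=\mu_\alpha\mu_\beta\Phi_{\alpha\beta}$. The equations
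$\sum_\beta(t_{\alpha\beta}s+t_{\beta\alpha}s^2)f_\beta=\mu_\alpha g_\alpha$ and
the equalities between weights form a linear system in $(\mu,t)$ with rational
coefficients. The inequalities $\mu_\alpha>0$ and
$t_{\alpha\beta},t_{\beta\alpha}>2|\Theta|B\mu_\alpha$ are strict. We may
therefore replace $(\mu,t)$ by a rational solution.

The rational vector
$p_\alpha=\mu_\alpha^{-1}(t_{\alpha\beta},t_{\beta\alpha})_{\beta}$ solves the
equation $Ap=g_\alpha$. It differs from an integer solution by a rational
combination of at most $2|\Theta|$ of the given generators of $\ker A$. Round
the coefficients of this combination up or down in all possible ways. This
writes $p_\alpha$ as a rational convex combination of integer solutions, each
within $2|\Theta|B$ of $p_\alpha$ in every entry. All entries of these solutions
are positive.

For a sufficiently divisible integer $C$ take $C\mu_\alpha$ elements of type
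$\alpha$, and assign to them these integer solutions $(n,n')$ so that the
average is $p_\alpha$. Give each element $n_\beta$ outgoing and $n'_\beta$
incoming half-edges with label $\beta$, as in the configuration model
\cite{Bol}. The elements of type $\alpha$ have in total $Ct_{\alpha\beta}$
outgoing half-edges with label $\beta$, and the elements of type $\beta$ have
the same number of incoming half-edges with label $\alpha$. Match these
arbitrarily, and let $Q_{ab}$ be the number of resulting edges from $a$ to $b$.
\end{proof}

\subsection{A periodic schedule}

The projection of $\OO$ to $K^\perp$ is dense, because
$(\rho\mathcal{B})^\perp$ spans $K^\perp$ and tends to zero. Adding a high power
of $\theta$ shows that the positive elements of $\OO$ also have dense
projection. Choose a finite set $\Theta_0\supset\mathcal{B}$ of positive
elements of $\OO$ such that $0$ is interior to the convex hull of
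$\Theta_0^\perp$. There are then weights $\nu_\kappa>0$ with
\begin{equation}\label{eq:nu}
\sum_{\kappa\in\Theta_0}\nu_\kappa\,\kappa^+\kappa=\iota .
\end{equation}
It follows that
\begin{equation}\label{eq:Gamma}
\Gamma:=\sum_{\kappa\in\Theta_0}\nu_\kappa\,\kappa\otimes\kappa
=\iota\otimes\iota+\Gamma^\perp,
\end{equation}
where $\Gamma^\perp\in K^\perp\otimes K^\perp$ is positive definite.

\begin{prop}\label{prop:periodic}
There are a graph with vertex set $I$, a product $U$ of moves in which every
vertex occurs exactly once, a positive vector $\lambda\in\OO^I$ whose entries
generate the additive group $\OO$, and a unit $q$ such that
\[
U\lambda=q\lambda,\qquad 0<q<1,\qquad |\sigma q|>1\ \text{ for }\sigma\ne\id .
\]
\end{prop}

\begin{proof}
Let $\MM=K$ and let $s$ be multiplication by $\eta=\zeta^{-1}$. Take the types
$\kappa\in\Theta_0$ with weights $\nu_\kappa$, and put $f_\kappa=\kappa$ and
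$g_\kappa=(1-\eta^3)\kappa$. The image of $A$ is $\OO$. Its kernel is generated
by relations independent of $N$ and by the relations $s^2\omega=s(\eta\omega)$
for $\omega\in\mathcal{B}$, with $\eta\omega$ expanded in the basis
$\mathcal{B}$. Hence we can take $B=O(Z)$.

On $\R\,\iota\otimes\iota$ and on $K^\perp\otimes K^\perp$ multiplication by
$1-\eta_{(1)}\eta_{(2)}$ is invertible. By (\ref{eq:Gamma}) we can define
\[
\Psi=\frac{F-\eta_{(2)}F^T}{1-\eta_{(1)}\eta_{(2)}}
=\frac{\eta_{(2)}^{-1}-\eta_{(2)}^2-\eta_{(1)}^{-1}\eta_{(2)}
+\eta_{(1)}^2\eta_{(2)}}{1-\eta_{(1)}\eta_{(2)}}\,\Gamma,
\qquad F=(\eta_{(2)}^{-1}-\eta_{(2)}^2)\Gamma .
\]
Then $\Psi+\eta_{(2)}\Psi^T=F$. On $\iota\otimes\iota$ the fraction acts as
$z+O(1)$. On $K^\perp\otimes K^\perp$ it is diagonal in a fixed complex basis,
with $\eta_{(1)}$ and $\eta_{(2)}$ replaced by conjugates of $\eta$. Their
moduli tend to infinity and are at most $Z$. Thus
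$\Psi=z\,\iota\otimes\iota+O(Z)$.

Let $\gamma_\kappa$ be the linear form on $\KR$ with
$(\gamma_\kappa\otimes\id)\Gamma=\kappa$. Then
$\sum_\kappa\nu_\kappa\gamma_\kappa(\xi)\kappa=\xi$ for all $\xi$, and
$\gamma_\kappa(\iota)=\kappa^+$. The matrix
\[
\Phi_{\kappa\kappa'}=(\gamma_\kappa\otimes\gamma_{\kappa'})\Psi
=z\,\kappa^+\kappa'^+ +O(Z)
\]
is a kernel, since the sum in Definition \ref{def:kernel} equals
$(\gamma_\kappa\otimes\id)(\eta_{(2)}\Psi+\eta_{(2)}^2\Psi^T)=(1-\eta^3)\kappa$.
By (\ref{eq:gap}), Lemma \ref{lem:real} gives a realization $Q$ for large $N$.

On $\G(Q)$ put $\lambda_{(a,j)}=\eta^jf_a$ for $j=0,1,2$. Let $U$ consist of the
moves at all vertices of phase $0$, then of phase $1$, then of phase $2$. By
(\ref{eq:real}) each move multiplies its coordinate by $q=\eta^3$.
\end{proof}

\begin{rem}
For related results on realizing degrees and fields by products of Dehn twists
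see Strenner \cite{Str} and Pankau \cite{Pan}.
\end{rem}

From now on $I$, $U$, $\lambda$ and $q$ are fixed, $\Omega$ is the adjacency
matrix of this graph, and $d=\Omega\lambda$. Put
\[
E=\sum_{i\in I}\lambda_i\otimes d_i=\sum_{i\in I}d_i\otimes\lambda_i,\qquad
c=\sum_{i\in I}\lambda_i^+d_i^+>0,
\]
and let $E^\perp$ be the component of $E$ in $K^\perp\otimes K^\perp$.

\begin{lem}\label{lem:energy}
The tensor $E^\perp$ is negative definite.
\end{lem}

\begin{proof}
A move which subtracts $p$ from a coordinate decreases
$\sum_{i,j}\Omega_{ij}\,x_i\otimes x_j$ by $2p\otimes p$. Applying this to the
moves of $U$ we get
\[
(1-q_{(1)}q_{(2)})E=C,\qquad
C=2\sum_{i}(1-q)\lambda_i\otimes(1-q)\lambda_i .
\]
The tensor $C$ is positive definite, and so is its component $C^\perp$ in
$K^\perp\otimes K^\perp$. Since $q^{-1}$ contracts $K^\perp$, we have
$E^\perp=-\sum_{j\ge1}(q^{-j}\otimes q^{-j})C^\perp$.
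\end{proof}

\section{Construction of the Expansion}\label{sec:exp}

We now take $\MM=K[s]$, with $s$ acting by multiplication, and let $N$ tend to
infinity once more. Implied constants do not depend on $N$. The coefficient of
$s^j$ in a polynomial $p$ is denoted by $p_j$, and we write
\[
[p]=p(s^{-1})\otimes p(s)\in(\KR\otimes\KR)[s,s^{-1}].
\]

\subsection{Block types and free types}

\begin{defn}\label{def:block}
For $\kappa\in\Theta_0$ and a choice of sign put $h=\kappa(1\pm s^2)$ and
\begin{gather*}
Y=(1-q^3s^3)\,h(s),\qquad Y^*=\zeta s\,(1-q^{-3}s^3)\,h(s/q),\\
X=Y-Y^*,\qquad W=Y^*-s^3Y.
\end{gather*}
A \emph{block type} is a triple $\alpha=(\kappa,\pm,i)$ with $i\in I$. Its data
are
\[
f_\alpha=X\lambda_i,\qquad g_\alpha=Wd_i,\qquad\mu_\alpha=\nu_\kappa/2 .
\]
\end{defn}

Since $X+W=(1-s^3)(1-q^3s^3)h$ and $s^3X+W=(1-s^3)Y^*$, these polynomials
satisfy
\begin{equation}\label{eq:block}
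\zeta s\cdot(X+W)(s/q)=s^3X+W .
\end{equation}
This identity is what will allow us to apply $U^k$ at the $k$-th step.

\begin{defn}\label{def:free}
Let $L=\OO s+\cdots+\OO s^5$. A \emph{free type} is a triple
$\alpha=(\varphi,\varphi',\varphi'')\in L^3$ with $\varphi_1>0$. Its data are
\[
f_\alpha=\rho^2\varphi+\rho\varphi'+\varphi'',\qquad g_\alpha=(1-s^3)f_\alpha .
\]
\end{defn}

Let $\Theta$ consist of all block types and of a finite set $\Theta_F$ of free
types, independent of $N$. For every type we have $\deg f_\alpha\le6$,
$\deg g_\alpha\le8$ and $g_{\alpha,0}=0$. Every coefficient $\xi$ of $f_\alpha$
or $g_\alpha$ satisfies
\begin{equation}\label{eq:size}
\xi^+=O(z),\qquad\xi^\perp=O(1).
\end{equation}
For free types $f_{\alpha,0}=f_{\alpha,6}=0$, and for block types
\begin{equation}\label{eq:ends}
f_{\alpha,0}=\kappa\lambda_i,\qquad
f_{\alpha,6}=\pm\zeta q^{-5}\kappa\lambda_i,\qquad
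g_{\alpha,1}=\zeta\kappa d_i .
\end{equation}
In both cases the number $u_\alpha=g_{\alpha,1}^+/z$ tends to a positive limit.

We show in Lemma \ref{lem:weights} that $\Theta_F$ can be chosen so that for
large $N$ there are weights $\mu_\alpha$ on $\Theta_F$, tending to positive
limits, with
\begin{align}
\sum_{\alpha\in\Theta_F}\mu_\alpha[f_\alpha]
&=\frac12E\sum_{\kappa,\pm}\frac{\nu_\kappa}{2}\big([Y^*]-[Y]\big),
\label{eq:E}\\
\sum_{\alpha\in\Theta_F}\mu_\alpha u_\alpha f_\alpha
&=cz\,s(1-q^{-3}s^3)\iota .\label{eq:M}
\end{align}
We use this set and these weights.

\subsection{The kernel}

\begin{defn}
A family of polynomials $r_\alpha\in\KR[s]$, $\alpha\in\Theta$, is
\emph{balanced} if
\[
\sum_{\alpha}\mu_\alpha\big(f_\alpha(s^{-1})\otimes r_\alpha(s)
-s^3\,r_\alpha(s^{-1})\otimes f_\alpha(s)\big)=0 .
\]
\end{defn}

If $(f,r)$ has a kernel $\Phi$, then $r$ is balanced. Indeed, both halves of the
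sum are then equal to
\[
\sum_{\alpha,\beta}\mu_\alpha\mu_\beta\Phi_{\alpha\beta}
\big(s\,f_\alpha(s^{-1})\otimes f_\beta(s)
+s^2f_\beta(s^{-1})\otimes f_\alpha(s)\big).
\]

\begin{lem}\label{lem:balanced}
The family $g$ is balanced, and
$\sum_{\alpha\in\Theta}\mu_\alpha u_\alpha f_\alpha=c\,(1-q^3s^3)\iota$.
\end{lem}

\begin{proof}
Apart from its weight, a free type contributes $2(1-s^3)[f_\alpha]$ to the sum
in the definition. The block types with given $\kappa$ and sign contribute
together
\[
E\big(X(s^{-1})\otimes W(s)-s^3\,W(s^{-1})\otimes X(s)\big)
=(1-s^3)E\big([Y]-[Y^*]\big),
\]
since the mixed terms in $Y$ and $Y^*$ cancel. The total vanishes by
(\ref{eq:E}).

For a block type $u_\alpha=\kappa^+d_i^+$. By (\ref{eq:nu}) we have
$\sum_{\kappa,\pm}\frac12\nu_\kappa\kappa^+h=\iota$, and moreover
$\iota\sum_id_i^+\lambda_i=c\iota$. The block types therefore contribute
$c(1-q^3s^3)\iota-cz\,s(1-q^{-3}s^3)\iota$ to the second sum, and it remains to
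add (\ref{eq:M}).
\end{proof}

\begin{prop}\label{prop:real}
For large $N$ the data $(f,g)$ have a realization with the properties stated in
Lemma \ref{lem:real}.
\end{prop}

\begin{proof}
By Lemma \ref{lem:balanced} the matrix
$\Phi^0_{\alpha\beta}=zu_\alpha u_\beta/c$ is a kernel for $(f,g^0)$, where
\[
g^0_\alpha=zu_\alpha(s+s^2)(1-q^3s^3)\iota .
\]
The family $r=g-g^0$ is balanced and has degree at most $8$. Its coefficients
satisfy (\ref{eq:size}), and in addition $r_{\alpha,0}=0$ and
$r_{\alpha,1}=g_{\alpha,1}^\perp=O(1)$. We show in Lemma \ref{lem:correction}
that under these conditions $(f,r)$ has a kernel $\Phi^1$ with entries $O(Z)$.
By (\ref{eq:gap}), the entries of the kernel $\Phi^0+\Phi^1$ for $(f,g)$ are
bounded below by a fixed positive multiple of $z$. By Lemma \ref{lem:relations}
the remaining hypotheses of Lemma \ref{lem:real} hold with $B=O(z^{1/2})$.
\end{proof}

\subsection{The schedule}\label{sub:schedule}

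Fix a large $N$ and a realization $(V,Q)$ as in Proposition \ref{prop:real}. In
this subsection and in Section \ref{sec:meas} elements of $K$ are treated as
real numbers, and implied constants may depend on $N$. Put
\[
\varepsilon_k=\zeta^{-k}q^{k(k-1)/2},\qquad
p\ev{k}=\sum_jp_j\,\varepsilon_{k+j}\quad\text{for }p\in K[s].
\]
From $q^k\varepsilon_{k+j}=\zeta q^{-j}\varepsilon_{k+j+1}$ we get
\begin{equation}\label{eq:shift}
(sp)\ev{k}=p\ev{k+1},\qquad q^k\,p\ev{k}=\big(\zeta s\,p(s/q)\big)\ev{k}.
\end{equation}
If $p_j$ is the lowest non-zero coefficient of $p$, then
\begin{equation}\label{eq:leading}
p\ev{k}=p_j\,\varepsilon_{k+j}\big(1+O(q^k)\big)\quad\text{as }k\to\infty .
\end{equation}

The weight of a block type $(\kappa,\pm,i)$ does not depend on $i$. The
elements of $V$ of block type can therefore be grouped into copies of $I$, on
each of which $\kappa$ and the sign are constant. We call these copies
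\emph{blocks}. Let $\G$ be obtained from $\G(Q)$ by adding the edges given by
$\Omega$ inside each block in each phase. \emph{Step $k$} consists of the
following moves in the phase $k$ mod $3$: apply $U^k$ to each block, and move
once at each vertex of free type. Define $x^{[k]}$ by
\[
x^{[k]}_{(a,\,j\bmod3)}=f_a\ev{j},\qquad j=k,k+1,k+2 .
\]
The entries of this vector lie in $\OO$, since $\zeta$ and $q$ are units.

\begin{prop}\label{prop:schedule}
Step $k$ takes $x^{[k]}$ to $x^{[k+1]}$. For all large $k_0$ the vector
$x^{[k_0]}$ is a positive solution of the schedule formed by the steps
$k_0,k_0+1,\ldots$
\end{prop}

\begin{proof}
During step $k$ the coordinates in the other two phases do not change. By
(\ref{eq:real}) their contribution to a move at $(a,k)$ is
\[
\sum_bQ_{ab}f_b\ev{k+1}+\sum_bQ_{ba}f_b\ev{k+2}=g_a\ev{k}.
\]
At a vertex of free type the new coordinate is thus
$(f_a-g_a)\ev{k}=f_a\ev{k+3}$.

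On a block the initial vector is $X\ev{k}\lambda$, and the contribution from
outside the block is $W\ev{k}\,\Omega\lambda$. If $v\in\R^I$ denotes the current
vector on the block, then $v+W\ev{k}\lambda$ evolves by the moves of the graph
on $I$ alone. After $U^k$ we therefore have
\[
v=\big(q^k(X+W)\ev{k}-W\ev{k}\big)\lambda=X\ev{k+3}\lambda,
\]
by (\ref{eq:shift}) and (\ref{eq:block}). This proves the first statement.

The lowest coefficient of $f_a$ is positive: it is $\kappa\lambda_i$ for a
block type and $f_{a,1}=zu_a$ for a free type. By (\ref{eq:leading}) the vector
$x^{[k]}$ is positive for large $k$. The vectors which occur in the course of
step $k$ are obtained from $x^{[k+1]}$ by inverse moves, so they are positive
as well.
\end{proof}

\section{Construction of the Invariant Measures}\label{sec:meas}

As in the examples of Veech \cite{V1} and Sataev \cite{Sat}, we obtain several
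invariant measures from a finite cover in which the exchange between the sheets
is summable.

\begin{defn}
Let $x$ be a positive solution of a schedule $(a_n)$ and let $e$ be an edge. If
$a_n$ is an end of $e$ and $b$ is the other end, put
$\delta_n=x_b^{(n-1)}/x_{a_n}^{(n-1)}$. Otherwise put $\delta_n=0$. We call $e$
\emph{light} if $\sum_n\delta_n<\frac12$.
\end{defn}

\begin{lem}\label{lem:cover}
Suppose that a positive solution on a connected graph has a light edge $e$ which
lies on a cycle. Then the graph has a connected $m$-fold cover on which the
lifted solution is a sum of $m$ linearly independent solutions.
\end{lem}

\begin{proof}
The graph stays connected when $e$ is deleted. Take $m$ copies of what remains,
called sheets, and join one end of $e$ in sheet $i$ to the other end in sheet
$i+1$, for $i\in\Z/m\Z$. This is a connected cover. Replace each move by the
moves at the $m$ lifts of its vertex, which are pairwise non-adjacent, and let
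$\tilde x^{(n)}$ be the lift of $x^{(n)}$.

Fix $n$ and a sheet $i$. Start from the vector which equals $\tilde x^{(n)}$ on
sheet $i$ and is zero elsewhere, and undo the lifts of the moves
$a_n,\ldots,a_1$. Call the result $y^{i,n}$. These vectors are non-negative and
$\sum_iy^{i,n}=\tilde x^{(0)}$. Suppose that a non-negative vector is at least
$t\tilde x^{(j)}$ on sheet $i$. After the $j$-th move is undone it is at least
$t(1-\delta_j)\tilde x^{(j-1)}$ there, as one sees by discarding the
contribution of the lift of $e$. Hence
\[
y^{i,n}\ge\Big(1-\sum_j\delta_j\Big)\tilde x^{(0)}\quad\text{on sheet }i .
\]
Let $n\to\infty$ along a subsequence on which $y^{i,n}$ has a limit $y^i$ for
every $i$. The $y^i$ are solutions and their sum is $\tilde x^{(0)}$. For a
vertex $a$ with lifts $a^1,\ldots,a^m$, the matrix $(y^i_{a^j}/x_a)_{i,j}$ is
non-negative, has column sums $1$ and has diagonal entries larger than
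$\frac12$. It is therefore invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the graph $\G$ of Section \ref{sub:schedule}. By Proposition
\ref{prop:real} every vertex of free type is joined to a vertex of free type in
the next phase. Following such edges we find a cycle all of whose vertices are
of free type. Let $e$ be an edge of this cycle, and restrict the schedule and
the solution of Proposition \ref{prop:schedule} to the connected component
of~$e$.

In step $k$ there is at most one move at an end of $e$. The coordinate at this
end is $f_a\ev{k}$, and the coordinate at the other end is $f_b\ev{k+1}$ or
$f_b\ev{k+2}$. Both $f_a$ and $f_b$ have their lowest term in degree one. By
(\ref{eq:leading}) the corresponding $\delta_n$ is
$O(\varepsilon_{k+2}/\varepsilon_{k+1})=O(q^k)$. Thus $e$ is light if $k_0$ is
large. The theorem now follows from Lemma \ref{lem:cover} and Proposition
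\ref{prop:iet}.
\end{proof}

\begin{rem}
The Sah--Arnoux--Fathi invariant of these exchanges vanishes. For $T_x$ it
equals $\sum_e(x_{e_-}\otimes x_{e_+}-x_{e_+}\otimes x_{e_-})\in K\otimes_\Q K$,
and this expression is unchanged by moves. If it is computed before step $k$,
its image under $\id\otimes\sigma$ is at most $|q\,\sigma q|^{k^2/2}e^{O(k)}$ in
modulus. This tends to zero for every $\sigma$, because $|q\,\sigma q|<1$.
\end{rem}

\begin{rem}
Suspending the exchanges of Theorem \ref{thm:main} as in \cite{M1} gives
translation surfaces with all relative periods in $K+i\Q$ whose vertical flow
is minimal and not ergodic. By Masur's criterion \cite{M2} the corresponding
Teichm\"uller geodesic rays diverge in moduli space.
\end{rem}

\section{Lemmas on weights, kernels and relations}\label{sec:lemmas}

It remains to prove the three lemmas quoted in Section \ref{sec:exp}. Again
$N\to\infty$, and implied constants do not depend on $N$.

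Let $\PP$ be the space of polynomials of degree at most $6$ over $\KR$, and let
$L_\R\subset\PP$ be the real span of $L$. We rescale $\PP$ by the map
$\DD p=\sum_jD_jp_js^j$, where the elements $D_j\in\KR$ are
\[
D_0=1,\qquad D_1=\cdots=D_5=z^{-1}\iota+(1-\iota),\qquad D_6=\zeta^{-1}.
\]
If $\xi$ satisfies (\ref{eq:size}), then
\begin{equation}\label{eq:D}
D_1\xi=O(1),\qquad D_6\xi=O(Z).
\end{equation}
For every type the limit $\tilde f_\alpha=\lim_{N\to\infty}\DD f_\alpha$ exists.
For a free type it is $\varphi^+\iota+(\varphi'')^\perp\in L_\R$. For a block
type it is congruent to $\kappa\lambda_i(1\pm q^{-5}s^6)$ modulo $L_\R$, by
(\ref{eq:ends}).

We use the matrix Fej\'er--Riesz theorem \cite{Ros}: a matrix Laurent polynomial
$\sum_{|j|\le l}\Pi_js^j$ which is Hermitian and positive definite on $|s|=1$
equals $R(s)^*R(s)$ there, for some matrix polynomial $R$ of degree at most
$l$. If the $\Pi_j$ are real, we can take real and imaginary parts of the rows
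of $R$. The Laurent polynomial is then a finite sum of terms $[p]$, where each
$p$ has real coefficients and degree at most $l$.

\begin{lem}\label{lem:weights}
There is a finite set $\Theta_F$ of free types with the following properties.
\begin{enumerate}
\item[(i)] For large $N$ there are weights on $\Theta_F$ which tend to positive
limits and satisfy (\ref{eq:E}) and (\ref{eq:M}).
\item[(ii)] The vectors $\tilde f_\alpha$, $\alpha\in\Theta_F$, span $L_\R$.
\item[(iii)] The set contains some triple together with all triples obtained
from it by adding $\omega s^j$ to one entry, where $\omega\in\mathcal{B}$ and
$1\le j\le5$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a basis of $K^\perp$. Its elements and $\iota$, multiplied by
$s,\ldots,s^5$, form a basis of $L_\R$. We view a symmetric tensor
$H\in L_\R\otimes L_\R$ both as a matrix in this basis and as a polynomial
$H(s_1,s_2)$ with coefficients in $\KR\otimes\KR$. Put $H^\flat=H(s^{-1},s)$ and
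$p=s(1-q^{-3}s^3)\iota$.

Averaging over the sign shows that the right hand side of (\ref{eq:E}) is
\[
E\,\Gamma\Big(\tfrac12\zeta_{(1)}\zeta_{(2)}
\big(1+q_{(1)}^{-2}q_{(2)}^{-2}\big)[1-q^{-3}s^3]-[1-q^3s^3]\Big).
\]
Let $\Pi^N$ be its product with $D_1\otimes D_1$. It involves only the powers
$s^{-3}$, $s^0$ and $s^3$. In terms of
$H=\sum_{\Theta_F}\mu_\alpha\,\DD f_\alpha\otimes\DD f_\alpha$, the conditions
(\ref{eq:E}) and (\ref{eq:M}) say that
\begin{equation}\label{eq:H}
H^\flat=\Pi^N,\qquad\text{the row of $H$ with index $\iota s$ is }cp .
\end{equation}
By (\ref{eq:Gamma}) we have $E\Gamma=c\,\iota\otimes\iota+E^\perp\Gamma^\perp$.
Therefore $\Pi^N$ converges to
\[
\Pi=\tfrac12\big(1+(q^+)^{-4}\big)\,c\,[p]-E^\perp\Gamma^\perp[1-q^3s^3].
\]
The tensor
$-E^\perp\Gamma^\perp=-\sum_\kappa\nu_\kappa(\kappa\otimes\kappa)E^\perp$ is
positive definite on $K^\perp$ by Lemma \ref{lem:energy}. No conjugate of $q$
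has modulus one, and $\frac12(1+(q^+)^{-4})>1$. Hence $\Pi-c[p]$ is positive
definite on $|s|=1$.

Let $\Delta$ be the identity matrix with the diagonal entry of index $\iota s$
replaced by zero. For small $\delta>0$ the Laurent polynomial
$\Pi-c[p]-\delta\Delta^\flat$ is still positive definite on $|s|=1$. By the
Fej\'er--Riesz theorem it equals $\sum_l[p^l]$ with polynomials
$p^l\in\KR[s]$ of degree at most $3$. Put
\[
H^\infty=c\,p\otimes p+\delta\Delta+\sum_ls^2p^l\otimes s^2p^l .
\]
The sum of the first two terms is positive definite, so $H^\infty$ is too. It
satisfies (\ref{eq:H}) with $\Pi$ in place of $\Pi^N$. Add the coefficients of
$s^0$, $s^3$ and $s^{-3}$ in $\Pi^N-\Pi$ to the coefficients of $s_1^2s_2^2$,
$s_1^2s_2^5$ and $s_1^5s_2^2$ in $H^\infty$. This gives symmetric tensors
$H^N\to H^\infty$ which satisfy (\ref{eq:H}).

The projections of $\OO$ to $\R\iota$ and to $K^\perp$ are both dense. As
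$\alpha$ runs through all free types, the vectors $\pm\tilde f_\alpha$ are
therefore dense in $L_\R$. Since $H^\infty$ is interior to the cone of positive
semidefinite tensors, there is a finite set $\Theta_F$ such that $H^\infty$ is
interior to the cone generated by the tensors
$\tilde f_\alpha\otimes\tilde f_\alpha$, $\alpha\in\Theta_F$. This implies (ii).
It remains true when $\Theta_F$ is enlarged, so we can arrange (iii).

These tensors span the space of symmetric tensors, and $H^\infty$ is a
combination of them in which all coefficients are positive. We have
$\DD f_\alpha\to\tilde f_\alpha$ and $H^N\to H^\infty$. For large $N$ we can
therefore write $H^N=\sum\mu_\alpha\,\DD f_\alpha\otimes\DD f_\alpha$ with
$\mu_\alpha$ tending to those coefficients. This proves (i).
\end{proof}

\begin{lem}\label{lem:correction}
Let $r$ be a balanced family of polynomials of degree at most $8$ whose
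coefficients satisfy (\ref{eq:size}). Suppose that $r_{\alpha,0}=0$ and
$r_{\alpha,1}=O(1)$. Then $(f,r)$ has a kernel with entries $O(Z)$.
\end{lem}

\begin{proof}
The vectors $\tilde f_\alpha$ span $\PP$, because those of free type span $L_\R$
and those of block type span $\PP/L_\R$. Hence
$\sum_\alpha\mu_\alpha\,\DD f_\alpha\otimes\DD f_\alpha$ tends to a positive
definite limit. Let $\gamma_\alpha$ be the linear form on $\PP$ defined by
$\sum_\beta\mu_\beta\gamma_\alpha(f_\beta)f_\beta=f_\alpha$. Then for all
$p\in\PP$
\begin{equation}\label{eq:dual}
\sum_\alpha\mu_\alpha\gamma_\alpha(p)f_\alpha=p,\qquad
\gamma_\alpha(p)=O(\|\DD p\|).
\end{equation}
Write $r=r'+r''$ with
$r'_\alpha=\sum_\beta\mu_\beta\gamma_\alpha(f_\beta)r_\beta$. By
(\ref{eq:dual}) the coefficients of $r''$ satisfy the same bounds as those of
$r$, and $\sum_\alpha\mu_\alpha f_\alpha\otimes r''_\alpha=0$. We find a kernel
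for each of the two parts.

\textbf{The part $r''$.} Write $r''_\alpha=sP_\alpha+s^2P'_\alpha$, where
\[
P_\alpha=\sum_{j=1}^7r''_{\alpha,j}s^{j-1},\qquad P'_\alpha=r''_{\alpha,8}s^6 .
\]
The constant term of $P_\alpha$ is $O(1)$, so (\ref{eq:D}) shows that
$\DD P_\alpha$ and $\DD P'_\alpha$ are $O(Z)$. Put
\[
\Phi''_{\alpha\beta}=\gamma_\beta(P_\alpha)+\gamma_\alpha(P'_\beta)=O(Z).
\]
The tensors $\sum\mu_\beta f_\beta\otimes P_\beta$ and
$\sum\mu_\beta f_\beta\otimes P'_\beta$ vanish. By (\ref{eq:dual}) we get
$\sum_\beta\mu_\beta\Phi''_{\alpha\beta}f_\beta=P_\alpha$ and
$\sum_\beta\mu_\beta\Phi''_{\beta\alpha}f_\beta=P'_\alpha$. Thus $\Phi''$ is a
kernel for $(f,r'')$.

\textbf{The part $r'$.} Consider the polynomial
\[
F(s_1,s_2)=s_2^{-1}\sum_\alpha\mu_\alpha f_\alpha(s_1)\otimes r_\alpha(s_2),
\]
and let $T$ now exchange the two variables as well as the two tensor factors.
The polynomial $F-s_2F^T$ has degree at most $7$ in each variable. It vanishes
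on the curve $s_1s_2=1$ because $r$ is balanced. Hence
\[
\Psi=\frac{F-s_2F^T}{1-s_1s_2}=\sum_{i,j=0}^6\Psi_{ij}\,s_1^is_2^j
\]
lies in $\PP\otimes\PP$, and it satisfies
\begin{equation}\label{eq:Psi}
\Psi+s_2\Psi^T=F .
\end{equation}
Put $\Phi'_{\alpha\beta}=(\gamma_\alpha\otimes\gamma_\beta)\Psi$. By
(\ref{eq:dual}) and (\ref{eq:Psi}),
\[
\sum_\beta\mu_\beta(\Phi'_{\alpha\beta}\,s+\Phi'_{\beta\alpha}\,s^2)f_\beta
=(\gamma_\alpha\otimes\id)(s_2\Psi+s_2^2\Psi^T)=r'_\alpha ,
\]
so $\Phi'$ is a kernel for $(f,r')$.

It remains to show that $(D_i\otimes D_j)\Psi_{ij}=O(Z)$. Expand
$(1-s_1s_2)^{-1}$ as a power series. This shows that $\Psi_{ij}$ is a sum of
boundedly many terms $\pm\mu_\alpha\,\xi\otimes\xi'$, where $\xi$ is
$f_{\alpha,i'}$ or $r_{\alpha,i'+1}$ for some $i'\le i$, and $\xi'$ is
$f_{\alpha,j'}$ or $r_{\alpha,j'+1}$ for some $j'\le j$. For $i=0$ we have
$D_i\xi=O(1)$ because $f_{\alpha,0}$ and $r_{\alpha,1}$ are bounded. By
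(\ref{eq:D}) the same holds for $1\le i\le5$, while $D_6\xi=O(Z)$. The same
bounds hold for $D_j\xi'$, and this gives the estimate unless $i=j=6$. In that
case we compare the coefficients of $s_1^6s_2^7$ in (\ref{eq:Psi}) and find
\[
(\Psi_{66})^T=\sum_\alpha\mu_\alpha f_{\alpha,6}\otimes r_{\alpha,8}.
\]
Here $D_6f_{\alpha,6}=O(1)$ by (\ref{eq:ends}), and $D_6r_{\alpha,8}=O(Z)$ by
(\ref{eq:D}).
\end{proof}

\begin{lem}\label{lem:relations}
For the types of Section \ref{sec:exp} the image of $A$ contains every
$g_\alpha$, and $\ker A$ is generated by vectors with entries $O(z^{1/2})$.
\end{lem}

\begin{proof}
In Definitions \ref{def:block} and \ref{def:free} replace $\rho$ by an
indeterminate $t$, and $\zeta$ by $t^2$. This gives a homomorphism
$\hat A:\Z^\Theta\times\Z^\Theta\to\OO[s,t]$ which does not depend on $N$, and
$A$ is obtained from it by setting $t=\rho$. By Lemma \ref{lem:weights}(iii) the
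image of $\hat A$ contains the group $\Lambda$ with basis
\[
\omega\,t^is^j,\qquad\omega\in\mathcal{B},\quad0\le i\le2,\quad2\le j\le7 .
\]
Fix a preimage of each of these basis elements.

In particular the image of $A$ contains $\OO s^2+\cdots+\OO s^7$. Modulo this
group $sf_\alpha\equiv f_{\alpha,0}s$ and $s^2f_\alpha\equiv f_{\alpha,6}s^8$. By
(\ref{eq:ends}) the numbers $f_{\alpha,0}$ generate $\OO$, and so do the
numbers $f_{\alpha,6}$. The image of $A$ is therefore $\OO s+\cdots+\OO s^8$,
which contains every $g_\alpha$.

Let $v\in\ker A$. The coefficient of $s$ in $\hat Av$ lies in $\OO$ and the
coefficient of $s^8$ lies in $\OO t^2$. Both vanish at $t=\rho$, so both are
zero. Hence $\hat Av$ is an element of $\Lambda$ which vanishes at $t=\rho$.
Division by $t-\rho$ shows that the group of such elements is generated by
\[
(t-\rho)\,\omega\,t^is^j,\qquad\omega\in\mathcal{B},\quad i=0,1,\quad2\le j\le7 .
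\]
The coordinates of $\rho\omega$ in the basis $\mathcal{B}$ are $O(z^{1/2})$, so
these generators have preimages with entries $O(z^{1/2})$. Together with a
fixed basis of $\ker\hat A$, these preimages generate $\ker A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AY} P. Arnoux and J.-C. Yoccoz, \emph{Construction de
diff\'eomorphismes pseudo-Anosov}, C. R. Acad. Sci. Paris S\'er. I Math.
\textbf{292} (1981), 75--78.

\bibitem{BCH} M. Bestvina, J. Chaika and S. Hensel, \emph{Ergodic measures in
strata}, arXiv:2508.16215.

\bibitem{Bol} B. Bollob\'as, \emph{A probabilistic proof of an asymptotic
formula for the number of labelled regular graphs}, European J. Combin.
\textbf{1} (1980), 311--316.

\bibitem{Bos} M. D. Boshernitzan, \emph{Rank two interval exchange
transformations}, Ergodic Theory Dynam. Systems \textbf{8} (1988), 379--394.

\bibitem{BC} M. D. Boshernitzan and C. R. Carroll, \emph{An extension of
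Lagrange's theorem to interval exchange transformations over quadratic fields},
J. Anal. Math. \textbf{72} (1997), 21--44.

\bibitem{Gab} D. Gabai, \emph{Almost filling laminations and the connectivity
of ending lamination space}, Geom. Topol. \textbf{13} (2009), 1017--1041.

\bibitem{K1} M. Keane, \emph{Interval exchange transformations}, Math. Z.
\textbf{141} (1975), 25--31.

\bibitem{K2} M. Keane, \emph{Non-ergodic interval exchange transformations},
Israel J. Math. \textbf{26} (1977), 188--196.

\bibitem{KN} H. B. Keynes and D. Newton, \emph{A ``minimal'', non-uniquely
ergodic interval exchange transformation}, Math. Z. \textbf{148} (1976),
101--105.

\bibitem{LLR} C. Leininger, A. Lenzhen and K. Rafi, \emph{Limit sets of
Teichm\"uller geodesics with minimal non-uniquely ergodic vertical foliation},
J. Reine Angew. Math. \textbf{737} (2018), 1--32.

\bibitem{M1} H. Masur, \emph{Interval exchange transformations and measured
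foliations}, Ann. of Math. (2) \textbf{115} (1982), 169--200.

\bibitem{M2} H. Masur, \emph{Hausdorff dimension of the set of nonergodic
foliations of a quadratic differential}, Duke Math. J. \textbf{66} (1992),
387--442.

\bibitem{Pan} J. Pankau, \emph{Salem number stretch factors and totally real
fields arising from Thurston's construction}, Geom. Topol. \textbf{24} (2020),
1695--1716.

\bibitem{Pen} R. C. Penner, \emph{A construction of pseudo-Anosov
homeomorphisms}, Trans. Amer. Math. Soc. \textbf{310} (1988), 179--197.

\bibitem{PLV} G. Poggiaspalla, J. H. Lowenstein and F. Vivaldi, \emph{Geometric
representation of interval exchange maps over algebraic number fields},
Nonlinearity \textbf{21} (2008), 149--177.

\bibitem{Rau} G. Rauzy, \emph{\'Echanges d'intervalles et transformations
induites}, Acta Arith. \textbf{34} (1979), 315--328.

\bibitem{Ros} M. Rosenblatt, \emph{A multi-dimensional prediction problem},
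Ark. Mat. \textbf{3} (1958), 407--424.

\bibitem{Sat} E. A. Sataev, \emph{On the number of invariant measures for flows
on orientable surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{39} (1975),
860--878.

\bibitem{Str} B. Strenner, \emph{Algebraic degrees of pseudo-Anosov stretch
factors}, Geom. Funct. Anal. \textbf{27} (2017), 1497--1539.

\bibitem{V1} W. A. Veech, \emph{Strict ergodicity in zero dimensional dynamical
systems and the Kronecker--Weyl theorem mod 2}, Trans. Amer. Math. Soc.
\textbf{140} (1969), 1--33.

\bibitem{V2} W. A. Veech, \emph{Gauss measures for transformations on the space
of interval exchange maps}, Ann. of Math. (2) \textbf{115} (1982), 201--242.

\end{thebibliography}

\end{document}
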